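\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\fF}{{\mathcal F}}
\newcommand{\gG}{{\mathcal G}}
\newcommand{\pP}{{\mathcal P}}
\newcommand{\p}{\partial}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\muCZ}{\mu_{\mathrm{CZ}}}
\numberwithin{equation}{section}

\title[Foliations on All Contact $3$--Manifolds]{Stable Finite Energy
Foliations on All Closed Contact $3$--Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every closed contact $3$--manifold, tight or overtwisted, has a
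nondegenerate contact form admitting a stable finite energy foliation, and that
such forms are $C^0$--dense. The leaves are spheres with at most four punctures,
and the number four is optimal. We also show that every overtwisted contact
structure has a nondegenerate contact form admitting no stable finite energy
foliation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Definitions and main results}

Wendl \cite{W08} proved that every closed overtwisted contact $3$--manifold
carries a stable finite energy foliation for a specially chosen Morse-Bott
contact form. The purpose of this paper is to remove the hypothesis on the
contact structure altogether. Moreover, the contact form will be nondegenerate
and uniformly close to any prescribed one.

Throughout, $M$ is a closed connected oriented $3$--manifold, $\xi$ is a positive
cooriented contact structure, and $S^1=\RR/\ZZ$. A contact form $\lambda$ has a
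Reeb vector field $X$, and is \emph{nondegenerate} if no closed orbit, simple or
multiply covered, has $1$ as an eigenvalue of its linearized return map. A
nondegenerate orbit is \emph{even} if these eigenvalues are real and positive,
and \emph{odd} otherwise. An \emph{admissible complex multiplication} is a complex
structure $J$ on $\xi$ compatible with $d\lambda$. It extends to an
$\RR$--invariant almost complex structure $\tilde J$ on $\RR\times M$ with
$\tilde J\p_a=X$.

A \emph{finite energy surface} is a punctured $\tilde J$--holomorphic curve
$\tilde u=(a,u):\dot\Sigma\to\RR\times M$ of finite nonzero Hofer energy. Its
punctures $\Gamma=\Gamma^+\cup\Gamma^-$ are asymptotic to closed orbits $P_z$, and
its energy is the sum of the periods at $\Gamma^+$, which bounds every one of the
periods. Given trivializations $\Phi$ of $\xi$ along these orbits, its index is
\begin{equation}\label{eq:index}
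\ind(\tilde u)=-\chi(\dot\Sigma)+2c_1^\Phi(u^*\xi)
+\sum_{z\in\Gamma^+}\muCZ^\Phi(P_z)-\sum_{z\in\Gamma^-}\muCZ^\Phi(P_z).
\end{equation}
We write $\tilde u*\tilde v$ for Siefring's intersection number \cite{Sie}.

\begin{defn}\label{def:stable}
Let $\lambda$ be nondegenerate. A \emph{finite energy foliation} for
$(M,\lambda,J)$ is a smooth $\RR$--invariant foliation $\fF$ of $\RR\times M$ by
embedded finite energy surfaces of uniformly bounded energy. Leaves other than
orbit cylinders are called \emph{nontrivial}. The foliation is \emph{stable} if
every nontrivial leaf has index $1$ or $2$, and $\tilde u*\tilde v=0$ for any two
nontrivial leaves, equal or not.
\end{defn}

This is the notion of stability used by Fish and Siefring \cite{FS}. It implies
the one in \cite{W08} (see Lemma~\ref{lem:stable}), so the main theorem holds for
either definition.

\begin{thm}\label{thm:main}
Let $(M,\xi)$ be any closed contact $3$--manifold, $\lambda_0$ any contact form
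for $\xi$, and $\epsilon>0$. There exist a nondegenerate contact form
$\lambda=e^k\lambda_0$ with $|k|<\epsilon$ and an admissible $J$ such that
$(M,\lambda,J)$ admits a stable finite energy foliation. Every nontrivial leaf is
a sphere with at most four punctures, whose asymptotic orbits are distinct and
simply covered.
\end{thm}

Unlike those of \cite{W08}, our leaves have punctures of both signs. The bound on
their number is sharp.

\begin{thm}\label{thm:four}
If $M$ is hyperbolic, then every stable finite energy foliation for
$(M,\lambda,J)$ has a leaf with at least four punctures.
\end{thm}

One cannot replace $C^0$ by $C^2$ in Theorem~\ref{thm:main}. Indeed, any contact
form $C^2$--close to that of the geodesic flow of a closed oriented hyperbolic
surface has only even orbits, whereas a stable foliation needs odd ones by
Lemma~\ref{lem:stable}. This example is tight. On the other hand, Hofer, Wysocki
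and Zehnder \cite{HWZ03} found stable foliations for \emph{all} nondegenerate forms
on the tight $3$--sphere, and one might hope for the same in the overtwisted case.
That fails on every overtwisted manifold.

\begin{thm}\label{thm:no}
Every overtwisted $(M,\xi)$ has a nondegenerate contact form $\lambda$ such that
$(M,\lambda,J)$ admits no stable finite energy foliation for any $J$. Moreover, for
every $E>0$ there is a $C^2$--neighborhood of $\lambda$ in which no nondegenerate
contact form admits a stable foliation with all leaves of energy at most $E$.
\end{thm}

In the last two theorems, stability is meant in the sense of
Definition~\ref{def:stable}.

\subsection{Outline of the proof}

Holomorphic pages of genus $g$, as constructed in \cite{W10c}, have index $2-2g$,
so they are stable only in the planar case. We get around this by cutting the
pages into planar pieces, along circles that change as one moves around the open
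book.

In \S\ref{sec:lift} we give a criterion for a foliation transverse to the Reeb
flow to be the projection of a stable finite energy foliation. It reduces
Theorem~\ref{thm:main} to a construction in dimension three. In
\S\ref{sec:book} we use positive stabilizations to make the monodromy of a
supporting open book trivial on the \emph{capped off} page. The pages are then
copies of one closed surface with moving punctures. This yields a loop of
subharmonic functions whose level sets cut every page into spheres with at most
four holes.

The cutting is done in \S\ref{sec:main} by a plug, which creates four closed Reeb
orbits parallel to a level circle and cuts an interval of pages along that circle.
Transversality to the Reeb flow limits how fast the conformal factor of the
contact form may decrease along a page, but there is no such limit across a cut.
With sufficiently many cuts we can therefore approximate any $\lambda_0$.
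Theorems~\ref{thm:four} and~\ref{thm:no} are proved in \S\ref{sec:obstr}.

\subsection{Discussion}

The closest earlier results after \cite{W08} are those of Abbas \cite{Abb} and
Wendl \cite{W10c}, following \cite{ACH}: every \emph{planar} contact structure has
a nondegenerate contact form with a stable foliation. By Etnyre \cite{Etn}, this
covers all overtwisted structures but not all tight ones. Fish and Siefring
\cite{FS} showed that the existence of a stable foliation survives contact
connected sums, and foliations adapted to spinal open books were built in
\cite{LVW}, where stability again requires planar pages. If one asks neither for
holomorphic leaves nor for genus zero, much more is known. Nondegenerate Reeb flows
are carried by broken books \cite{CDR}, and by a recent preprint of
Cristofaro-Gardiner and Edtmair \cite{CGE}, every Reeb flow has a Birkhoff section.

Several of our ingredients are borrowed. The correspondence between gradient lines
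and $S^1$--invariant holomorphic cylinders is standard, cf.~\cite{Bou} and
\cite[\S4.2]{W08}. Simplifying a monodromy by right-handed twists is familiar from
the construction of symplectic caps \cite{EH}, where the twists come from surgery
rather than stabilization. Cutting surfaces along level sets of a family of
functions goes back to Hatcher and Thurston \cite{HT}, and the mirror symmetry of
our plug is Wilson's device \cite{Wil}. The blown up toral automorphism in
\S\ref{sec:ot} is modelled on a construction of Berger and Turaev \cite{BT}.

The discussion in \cite[\S1.3]{W08} proposes, as the next step in a program of
Hofer, to deform a foliation on an overtwisted manifold to a foliation (or a
similar object) for a generic contact form. Theorem~\ref{thm:no} shows that no
argument with locally uniform energy bounds can produce stable foliations for
generic forms. We do not know whether they exist generically on overtwisted
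manifolds when no such bound is required. Nor do we know whether
Theorem~\ref{thm:main} holds in the $C^1$--topology.

\section{Lifting transverse foliations}\label{sec:lift}

\subsection{Properties of stable foliations}

For a finite energy surface of genus $g$ with set of even punctures $\Gamma_0$, put
$2c_N(\tilde u)=\ind(\tilde u)-2+2g+\#\Gamma_0$. We use the following known facts
about connected curves that do not cover orbit cylinders.
\begin{enumerate}
\item[(F1)] The number $\tilde u*\tilde v$ is homotopy invariant, and is positive if
the curves intersect and have distinct images. For simple curves,
$\tilde u*\tilde u\ge c_N(\tilde u)\ge0$. See \cite{Sie,HWZ95,W20}.
\item[(F2)] An immersed curve with $\ind(\tilde u)>c_N(\tilde u)$ is Fredholm regular
\cite{W10b}.
\item[(F3)] A sequence of curves with embedded projections to $M$, bounded genus and
bounded energy has a subsequence converging to a holomorphic building
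\cite{BEHWZ}. The building has no nodes, and each component is a trivial cylinder
or has embedded projection \cite[Theorem~1]{W10a}.
\end{enumerate}
The asymptotic orbits of a finite energy foliation form a link $\pP$, and the
nontrivial leaves project to the leaves of a smooth foliation of $M\setminus\pP$.
These are properly embedded and transverse to $X$; see \cite[\S1.1]{W08}. Leaves of
index $1$ are called \emph{rigid}.

\begin{lemma}\label{lem:stable}
Let $\fF$ be a stable finite energy foliation.
\begin{enumerate}
\item[(i)] Each nontrivial leaf $\tilde u$ is a sphere with exactly
$2-\ind(\tilde u)$ even punctures.
\item[(ii)] Each leaf is regular, and all nearby curves in its moduli space are leaves.
\item[(iii)] Up to $\RR$--translation there are finitely many rigid leaves. Any
sequence of index $2$ leaves has a subsequence converging, up to translation, to a
leaf or to a building made of trivial cylinders and two rigid leaves joined at one
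pair of punctures.
\end{enumerate}
\end{lemma}
\begin{proof}
By (F1) we have $c_N=0$, which gives (i), and (F2) gives regularity. A curve near a
nontrivial leaf is simple and meets some nontrivial leaf. By (F1) it has the same
image as that leaf. Cylinders over nondegenerate orbits are regular and isolated,
so (ii) follows. In (F3), each component of the limit is tangent to $\fF$, so each
nontrivial one is a leaf and has index at least $1$. Since the index is additive and
the limit has arithmetic genus zero, we obtain the second claim of (iii), as well as
compactness of the set of rigid leaves modulo $\RR$. By regularity that set is also
discrete.
\end{proof}

We also need the following relative genericity result \cite[Appendix]{ABW}.

\begin{lemma}\label{lem:generic}
Given a contact form $\lambda$ and an open set $U\subset M$, there are arbitrarily
$C^\infty$--small functions $k$, vanishing outside $U$, such that every closed orbit
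of $e^k\lambda$ meeting $U$ is nondegenerate.
\end{lemma}

\subsection{Invariant models}\label{sec:model}

Let $D$ be a disk or rectangle, oriented by an area form $d\alpha$, and let
$H:D\to(0,\infty)$ be smooth. On $S^1\times D$, with $y$ the coordinate on $S^1$,
consider the contact form
\begin{equation}\label{eq:model}
\lambda=H\,(dy+\alpha).
\end{equation}
The projection identifies $\xi$ with $TD$, and we use it to regard vector fields on
$D$ as sections of $\xi$. Then
$$
X=H^{-1}\p_y+Z,\qquad\text{where }\iota_Zd\alpha=H^{-2}dH .
$$
Critical points of $H$ thus give closed orbits. Given a metric on $D$, the
\emph{gradient foliation} of the complement of these orbits has as leaves the
cylinders $S^1\times\gamma$, where $\gamma$ is a nonconstant gradient line of $H$. As
\begin{equation}\label{eq:dH}
d\lambda(\,\cdot\,,\p_y)=dH,
\end{equation}
the form $d\lambda$ is nonzero on its leaves.

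The metric defines a complex structure on $D$, and so an admissible $J$. Writing
$\nabla$ for the gradient of the conformally equivalent metric
$d\alpha(\cdot,J\cdot)$, we have $JZ=H^{-2}\nabla H$ and hence
\begin{equation}\label{eq:W}
W:=-\tilde J\p_y=H\,\p_a+H^{-1}\nabla H .
\end{equation}
The fields $W$ and $\p_y$ commute. They span a smooth $\RR$--invariant foliation of
all of $\RR\times S^1\times D$ by holomorphic cylinders, with conformal coordinates
$(s,t)$ given by their flows. It consists of orbit cylinders and lifts of the
leaves of the gradient foliation. A gradient line that converges to a nondegenerate
critical point $p$ in forward (backward) time gives a positive (negative) puncture at
the simply covered orbit $S^1\times\{p\}$.

\begin{defn}\label{def:standard}
Let $\gG$ be a foliation of the complement of some closed orbits of $\lambda$. One of
these orbits is \emph{standard} if it has the form $S^1\times\{p\}$ in a neighborhood
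as in \eqref{eq:model}, where $\gG$ is a gradient foliation and $p$ is a nondegenerate
critical point of $H$. If $p$ is an extremum, we require in addition polar coordinates
$(\rho,\vartheta)$ near $p$, with $\vartheta\in S^1$, such that
\begin{equation}\label{eq:ellipsoid}
d\alpha=d(\pi\rho^2)\wedge d\vartheta,\qquad 1/H=h_0+h_1\pi\rho^2,
\end{equation}
where $h_1/h_0\in(-1,1)$ is irrational.
\end{defn}

Let $\Phi$ be the trivialization along a standard orbit given by a basis of $T_pD$.
Near an extremum we can add a function on $D$ to $y$ so that
$\alpha=\pi\rho^2d\vartheta$, and then $X=h_0\p_y+h_1\p_\vartheta$. At a saddle, $Z$
has a hyperbolic zero. In each case all covers of the orbit are nondegenerate, a
small closed neighborhood contains no other closed orbit, and
\begin{equation}\label{eq:CZ}
\muCZ^\Phi=1,\ 0,\ -1\quad\text{at a maximum, saddle, minimum respectively.}
\end{equation}

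\subsection{A lifting criterion}

Suppose $d\lambda$ is nowhere zero on the leaves of a foliation $\gG$, and orient the
leaves by it. Define a vector field $Y$ tangent to $\gG$ by
$\iota_Yd\lambda=\lambda$ on $T\gG$, and let $T$ be its zero set. Away from $T$ it
spans $\xi\cap T\gG$. Its direction depends only on the cooriented $\xi$ and the
oriented $\gG$. For any function $k$,
\begin{equation}\label{eq:conformal}
d(e^k\lambda)=e^k\,(1+Yk)\,d\lambda\quad\text{on }T\gG.
\end{equation}
Complex structures on leaves are always assumed to induce the given orientation and
to be smooth as endomorphisms of $T\gG$.

\begin{prop}\label{prop:lift}
Let $\lambda$ be a nondegenerate contact form, $\pP$ a finite union of closed orbits
and $\gG$ a smooth foliation of $M\setminus\pP$. Assume:
\begin{enumerate}
\item[(a)] $d\lambda$ is nowhere zero on the leaves.
\item[(b)] Each orbit in $\pP$ is standard.
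\item[(c)] Each leaf is a sphere with at most four punctures. Each of its ends is a
half-cylinder $S^1\times\gamma$ in one of the standard neighborhoods, with $\gamma$
converging to the critical point. At most one end of each leaf converges to a saddle.
\item[(d)] There is a smooth leafwise closed $1$--form $\eta$ on $T\gG$ with
$\eta(Y)>0$ away from $T$ and $\eta(\p_y)=0$ near $\pP$. Near $T$ we have
$\eta=\lambda'\circ j'$, for a leafwise complex structure $j'$ and a contact form
$\lambda'$ for $\xi$ with $d\lambda'>0$ on the leaves.
\end{enumerate}
Then for some admissible $J$, the foliation $\gG$ is the projection of a stable finite
energy foliation for $(M,\lambda,J)$.
\end{prop}

\begin{proof}
\emph{Step 1: we can arrange that $\eta=\lambda\circ j$ everywhere.}
The set $T$ is compact, since $\lambda(\p_y)>0$ near $\pP$. Near $T$ put
$\lambda_t=(1-t)\lambda'+t\lambda$, and define $V_t$ tangent to $\gG$ by
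$\iota_{V_t}d\lambda_t=-\dot\lambda_t$ on $T\gG$. This is a multiple of $Y$, so
$\lambda_t(V_t)=0$ and $V_t$ vanishes on $T$. Cut it off outside a small neighborhood
of $T$ and let $\psi$ be its time-one map. By Cartan's formula,
$\psi^*\lambda=\lambda'$ on $T\gG$ near $T$. Moreover $\psi$ preserves each oriented
trajectory of $Y$. Replacing $(\eta,j')$ by $(\psi_*\eta,\psi_*j')$, we may thus assume
$\lambda'=\lambda$.

Near $\pP$, use the leafwise coordinates $(s,t)$ of \S\ref{sec:model}. Since $\eta$ is
closed and kills $\p_y$, it has the form $e(s)\,ds$ on each leaf, with $e>0$. So does
the form $H\,ds=\lambda\circ j$ of the model. Interpolating with a $y$--independent
cutoff function, we make $\eta$ equal to the latter near $\pP$, while keeping it closed
and positive on $Y$.

Away from $T$ we have $\eta\wedge\lambda=\eta(Y)\,d\lambda>0$ on the leaves, so there is
a unique complex structure $j$ with $\lambda\circ j=\eta$. It extends over $T$ as $j'$.

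\emph{Step 2: the holomorphic foliation.}
The projection $\pi:T\gG\to\xi$ along $X$ is an isomorphism preserving $d\lambda$. Put
$J=\pi j\pi^{-1}$. Near $\pP$ this is the $J$ of the model, so it extends to an
admissible complex multiplication on $M$.

If $u$ is the inclusion of a leaf, the Cauchy-Riemann equation for $(a,u)$ reads
$\pi\circ j=J\circ\pi$ and $da=\lambda\circ j$. The first equation holds by definition.
The closed form $\eta$ vanishes on the circles around the ends, which generate the first
homology of the leaf because the genus is zero. Hence the second equation has a solution
$a$, unique up to a constant.

The resulting curves, together with $\RR\times\pP$, are the leaves of an
$\RR$--invariant foliation $\fF$. It is smooth: away from $\pP$ its tangent distribution
is $\{(\eta(v),v):v\in T\gG\}$, and near $\pP$ it is spanned by $W$ and $\p_y$. By (c) its
leaves are embedded finite energy surfaces, with energy at most four times the largest
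period in $\pP$.

\emph{Step 3: stability.}
On each end the vector $\pi\p_s$, viewed in $TD$, is independent of $t$. Hence
$c_1^\Phi(u^*\xi)=\chi(\dot\Sigma)$ by the Poincar\'e-Hopf theorem. Ends at maxima are
positive and ends at minima are negative, so \eqref{eq:index} and \eqref{eq:CZ} give
$$
\ind(\tilde u)=\chi(\dot\Sigma)+\#\{\text{ends at extrema}\}
=2-\#\{\text{ends at saddles}\}\in\{1,2\}.
$$

For curves with simply covered ends, $\tilde u*\tilde v$ is computed as follows
\cite{Sie,W20}. Push the ends of $\tilde v$ in a direction constant with respect to
$\Phi$, and count intersections with $\tilde u$. Then add
$\lfloor\muCZ^\Phi/2\rfloor$ for each pair of positive punctures at a common orbit, and
subtract $\lceil\muCZ^\Phi/2\rceil$ for each such pair of negative punctures. By
\eqref{eq:CZ} all these corrections vanish. After translating $\tilde v$ if necessary,
two nontrivial leaves $\tilde u,\tilde v$ are disjoint. Their ends are products of $S^1$
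with arcs in the $3$--manifolds $\RR\times D$. The push can be made by moving these arcs,
and a generic such move leaves the arcs of $\tilde u$ and $\tilde v$ disjoint. Thus
$\tilde u*\tilde v=0$.
\end{proof}

\section{An open book with small pieces}\label{sec:book}

\subsection{Stabilization}

We use Giroux's results \cite{Gir} that every $\xi$ is supported by an open book, that
the open book determines $\xi$ up to isotopy, and that a positive stabilization supports
the same contact structure.

Given a page, let $S$ be the closed surface obtained by capping its boundary with disks
$D_0,\dots,D_n$, with centers $z_0,\dots,z_n$. The monodromy, extended by the identity,
defines an element of the mapping class group $\Mod(S,z_0)$ with one marked point.

\begin{lemma}\label{lem:stabilize}
Every $\xi$ is supported by an open book for which this element is trivial.
\end{lemma}
\begin{proof}
Start with a supporting open book, stabilized so that $n\ge1$. Any simple closed curve
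$c\subset S\setminus D_0$ can be isotoped in $S\setminus D_0$ so that it misses
$D_2,\dots,D_n$ and crosses $D_1$ in a single arc. Add to the page a band in $D_1$ along
this arc, and compose the monodromy with the right-handed Dehn twist $t_c$. This is a
positive stabilization. It splits $D_1$ into two disks, leaves $(S,z_0)$ unchanged, and
multiplies our element by $t_c$.

It remains to recall that right-handed twists generate $\Mod(S,z_0)$ as a monoid. The
group is trivial in genus zero. In genus $g\ge1$ it is generated by twists about
nonseparating curves, which are all conjugate, and a chain of $2g$ curves satisfies
$(t_1\cdots t_{2g})^{4g+2}=1$ in $\Mod(S,z_0)$; see \cite{FM}. So the inverse of each
generator is a product of right-handed twists.
\end{proof}

\subsection{A loop of subharmonic functions}

Let $f$ be a proper function on an open surface, bounded below and without local maxima.
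A \emph{level circle} is a component of a regular level set. A \emph{piece} is a component
of the complement of finitely many level circles, and its \emph{weight} is the number of
its ends plus the number of local minima of $f$ in it. A piece is \emph{small} if it has
genus zero and weight at most $4$.

\begin{lemma}\label{lem:small}
A level circle in a small piece separates it into two small pieces.
\end{lemma}
\begin{proof}
The circle separates because the genus is zero, and the two weights add up to at most $6$.
Each is at least $2$, since a disk bounded by a level circle contains a local minimum.
\end{proof}

\begin{prop}\label{prop:book}
There exist an open book $\theta:M\setminus B\to S^1$, a contact form $\lambda_*$ for
$\xi$ and a smooth proper function $f:M\setminus B\to\RR$, bounded below, with the
following properties. Here $Y$ and $T$ refer to $\lambda_*$ and the foliation by pages,
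and $f_\theta$ is the restriction of $f$ to a page.
\begin{enumerate}
\item[(i)] $d\lambda_*>0$ on the pages and $Yf>0$ away from $T$. Near $T$ we have
$df_\theta=\lambda_*\circ j$ for a leafwise complex structure $j$. In particular, no
$f_\theta$ has a local maximum.
\item[(ii)] Near each component of $B$ we have
$\lambda_*=H(\rho)(dy+\pi\rho^2d\theta)$ and $f=f(\rho)$, and this component is a standard
orbit at a maximum of $H$.
\item[(iii)] For each $\theta_0$ there is a finite set $C\subset\RR$ such that, for all
$\theta$ near $\theta_0$, $C$ consists of regular values of $f_\theta$ and
$f_\theta^{-1}(C)$ cuts the page into small pieces.
\end{enumerate}
\end{prop}

\begin{proof}
Take the open book of Lemma~\ref{lem:stabilize}. Its capped off mapping torus is a trivial
bundle $S\times S^1$, in which the centers of the disks trace disjoint sections
$z_i(\theta)$, with $z_0$ constant. The meridians of the binding give framings of these
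sections, and the framed sections determine the open book. Fix a complex structure $j$ on
$S$ and write $d^cF=-dF\circ j$.

\emph{Step 1: inserting a pole.}
Fix a cutoff function $\chi$ supported in $[0,1)$ and equal to $1$ on $[0,\frac12]$. For a
strictly subharmonic function $F$ on a coordinate disk $\{|w|\le1\}$ and small $\nu>0$, set
\begin{equation}\label{eq:pole}
F^\nu=\bigl(1-\chi(|w|/\nu^2)\bigr)F+\nu\,\chi(|w|)/|w| .
\end{equation}
This equals $F$ near the boundary and $\nu/|w|$ near $0$. We claim that it is strictly
subharmonic, and that it has no local minimum if $F$ has no critical point.

On $|w|\ge\frac12$ it is $C^2$--close to $F$, so both claims hold there. On $|w|\le\nu^2$
the first term has gradient $O(\nu^{-2})$ and Laplacian $O(\nu^{-4})$. The second term has
gradient of norm at least $\nu^{-3}$ and Laplacian at least $\nu^{-5}$, so it dominates. In
between, $F^\nu=F+\nu/|w|$ is strictly subharmonic. A critical point there has
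$\nu/|w|^2=|\nabla F|$, so $|w|$ is of order $\nu^{1/2}$. The Hessian of $\nu/|w|$ then has
the eigenvalue $-\nu/|w|^3$, of order $-\nu^{-1/2}$, which rules out a minimum.

These estimates are uniform in compact families. The proof of subharmonicity also applies
if $F$ is a smooth function plus a multiple of $\log|w|$, since this costs only a factor
$|\log\nu|$.

\emph{Step 2: a fixed Morse function.}
Solving the Poisson equation gives a function on $S\setminus\{z_0\}$ whose $dd^c$ is a
positive area form of $S$, with a singularity $-c\log|w|$, $c>0$, at $z_0$. Apply
\eqref{eq:pole} at $z_0$ and perturb away from $z_0$. We obtain a strictly subharmonic Morse
function $F$ on $S\setminus\{z_0\}$ with distinct critical values, equal to a positive
multiple of $1/|w|$ near $z_0$.

Call the critical values of $F$ and the numbers $F(z_i(\theta))$, $i\ge1$, the \emph{special
values} at time $\theta$, counted with multiplicity. Perturb the loops $z_i$, $i\ge1$, so
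that they avoid the critical points and no three special values ever coincide. This is
possible because both conditions fail only in codimension two. We can then cover $S^1$ by
the interiors of finitely many closed arcs $I$, each with a finite set $C_I\subset\RR$, such
that for $\theta\in I$:
\begin{itemize}
\item $C_I$ contains no special value;
\item each component of $\RR\setminus C_I$ contains at most two special values, at most one
of which is a critical value.
\end{itemize}
Consequently each component of $S\setminus(\{z_0\}\cup F^{-1}(C_I))$ is of one of three
types: a disk containing one minimum and at most one $z_i(\theta)$; an annulus containing no
critical point and at most two of the $z_i(\theta)$; or a pair of pants containing one saddle
and at most one $z_i(\theta)$.

\emph{Step 3: the function $f$.}
For $i\ge1$, choose disjoint holomorphic coordinate disks centered at the $z_i(\theta)$,
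depending smoothly on $\theta\in S^1$ and inducing the given framings. Take them so small
that they avoid $z_0$, the critical points of $F$ and, for $\theta\in I$, a neighborhood of
$F^{-1}(C_I)$. At $z_0$ the framing is induced by $e^{2\pi im\theta}w$ for some integer $m$.
Define $f_\theta$ on $S\setminus\{z_0,z_1(\theta),\dots,z_n(\theta)\}$ by applying
\eqref{eq:pole} to $F$ in each of the $n$ disks. This creates no local minima, so for
$\theta\in I$ the circles $F^{-1}(C_I)$ cut out planar surfaces of weight at most $4$. Given
$\theta_0$ interior to $I$, move $C_I$ slightly to a set $C$ of regular values of
$f_{\theta_0}$. By properness these remain regular for nearby $\theta$. Since
$f_\theta^{-1}(C)\supset F^{-1}(C)$, Lemma~\ref{lem:small} gives (iii).

\emph{Step 4: the contact form.}
We follow Thurston and Winkelnkemper \cite{TW}. Near each section write the framed coordinate
as $e^{-2\pi(s+iy)}$. Then $d^cf_\theta=x\,dy$, where $x=2\pi f$. For large $R_0$, the set
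$\{f\le R_0\}$ is the mapping torus of our open book. By a partition of unity, choose on it a
$1$--form $\beta$ that restricts to $d^cf_\theta$ on each page and equals $x\,dy$ near the
boundary. For a large constant $K$ the form $\lambda_*=\beta+K\,d\theta$ is contact, and on
the pages it satisfies $d\lambda_*>0$ and $\lambda_*\circ j=df_\theta$.

Near the boundary define $\rho$ by $\pi\rho^2=K/x$. Then
$\lambda_*=H(dy+\pi\rho^2d\theta)$ with $H=K/\pi\rho^2$. Fill in the solid tori with polar
coordinates $(\rho,\theta)$. Extend $H(\rho)$ so that $H'<0$ for $\rho>0$ and
\eqref{eq:ellipsoid} holds near $0$, with $h_1/h_0\in(0,1)$ irrational. Keep
$f=K/(2\pi^2\rho^2)$ there. Now (i) and (ii) hold. The kernel of $\lambda_*$ is supported by
the open book, so after an isotopy it is $\xi$.
\end{proof}

\section{The main construction}\label{sec:main}

\subsection{The plug}

\begin{lemma}\label{lem:plug}
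There is a Morse function $h(x,\tau)$ on $[-2,2]^2$, equal to $x$ near the boundary, whose
critical points are a maximum, a minimum and two saddles $q_\pm$. For some $\tau_0\in(0,1)$,
its Euclidean gradient lines behave as follows.
\begin{enumerate}
\item[(i)] If $|\tau|>\tau_0$, the line entering at $(-2,\tau)$ exits at $(2,\tau)$.
\item[(ii)] If $|\tau|<\tau_0$, the line entering at $(-2,\tau)$ ends at the maximum, and the
line exiting at $(2,\tau)$ begins at the minimum.
\item[(iii)] The line entering at $(-2,\pm\tau_0)$ ends at $q_\pm$, and the line exiting at
$(2,\pm\tau_0)$ begins at $q_\pm$.
\item[(iv)] The remaining nonconstant lines are one from the minimum to each saddle, one from
each saddle to the maximum, and an open interval of lines from the minimum to the maximum.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $h=x-b(\tau)m(x)$, with $b$ and $m$ supported in $[-1,1]$ and chosen as follows. The
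function $b$ is even, with $b(0)=1$, $b''(0)<0$ and $b'<0$ on $(0,1)$. The function $m$ is odd
and positive on $(0,1)$, with $m'(0)>1$, and $m'=1$ only at two points $\pm x_*$, where
$x_*>0$ and $m''(x_*)<0$. Critical points solve $bm'=1$ and $b'm=0$. They are a maximum
$(-x_*,0)$ with $h>0$, a minimum $(x_*,0)$ with $h<0$, and two saddles $q_\pm$ on the axis
$\{x=0\}$, along which $h=0$.

The Hessian at $q_\pm$ is off-diagonal, so each saddle has one incoming separatrix on each side
of the axis. Since $h<0$ on them, they cannot cross the axis or come from the maximum or a
saddle. Hence the right one comes from the minimum, and the left one enters through the left
edge. It does so at a height $\pm\tau_0$ with $0<\tau_0<1$, because $h$ is even in $\tau$ and
the lines $\tau=0,\pm1$ are invariant.

Every other line entering on the left either crosses the axis transversely or ends at the
maximum. Both conditions are open. So the behavior is constant on each of the three remaining
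intervals of heights, and can be read off from $\tau=0,\pm2$. Since $h$ is odd in $x$, the
reflection $x\mapsto-x$ reverses the flow, and a line crossing the axis is its own mirror
image. This proves (i)--(iii). Finally, the two separatrices divide the circle of lines leaving
the minimum into two arcs. By the same openness argument, applied to the two lines in
$\{\tau=0\}$, one arc exits on the right and the other ends at the maximum.
\end{proof}

We now prove Theorem~\ref{thm:main}. Say that $e^k\lambda$ is \emph{$\epsilon$--close} to
$\lambda$ if $|k|<\epsilon$. It suffices to produce a form $5\epsilon$--close to $\lambda_0$.

\subsection{Choosing the cuts}\label{sec:cuts}

Take the data of Proposition~\ref{prop:book} and write $\lambda_0=e^{k_0}\lambda_*$. For an
isotopy $\psi_t$ of $S^1$, the maps
$$
(y,\rho,\theta)\mapsto\bigl(\psi_t(y),\sqrt{\psi_t'(y)}\,\rho,\theta\bigr)
$$
form a contact isotopy near a component of $B$. It extends to $M$ by cutting off its
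Hamiltonian. Transporting our data by such isotopies, we may assume that $y$ parametrizes each
component of $B$ proportionally to $\lambda_0$, so that $k_0$ is locally constant on $B$.
Replacing $\lambda_0$ by an $\epsilon$--close form, we may then assume that $k_0$ is locally
constant on $\{f\ge R\}$ for some large $R$.

On $T$ we have $1+Yk_0=1$, and elsewhere $Yf>0$. By compactness there is thus $L>0$ with
$1+Yk_0+L\,Yf>0$ on $\{f\le R\}$. Choose a smooth nondecreasing $\sigma:\RR\to\RR$ with
$\sigma'=L$ on $(-\infty,R]$ and $\sigma'=0$ on $[R+1,\infty)$, and set
\begin{equation}\label{eq:mu}
g=\sigma\circ f,\qquad \mu=e^{g}\lambda_0 .
\end{equation}
By \eqref{eq:conformal}, $d\mu>0$ on the pages. Near each component of $B$, the form $\mu$ is a
constant multiple of $\lambda_*$. We shall cut the pages using $\mu$, and cancel the large
factor $e^g$ afterwards.

A \emph{system} over a closed arc $I\subset S^1$ is a finite set $C$ of regular values of all
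the $f_\theta$, $\theta\in I$, such that
\begin{itemize}
\item $f_\theta^{-1}(C)$ cuts each of these pages into small pieces;
\item $\sigma$ varies by less than $\epsilon$ on each component of $[\min f,\infty)\setminus C$.
\end{itemize}
By Proposition~\ref{prop:book}(iii), Sard's theorem and Lemma~\ref{lem:small}, there is a system
over some neighborhood of each point of $S^1$. A small perturbation of a system is again a
system. Choose two finite collections $\cC_0,\cC_1$ of systems, such that the interiors of the
arcs of each collection cover $S^1$ and no level occurs twice among all these systems. The sets
$f^{-1}(C)\cap\theta^{-1}(I)$ then form a finite family of disjoint annuli
$A\cong S^1\times I$, all transverse to $Y$. Fix disjoint neighborhoods of them, away from $T$
and $B$, on each of which $g$ varies by less than $\epsilon$.

\subsubsection*{Coordinates near an annulus}
The level circles in $A$ are transverse to $\xi$. Choose $y:A\to S^1$ constant along the line
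field $\xi\cap TA$ and parametrizing these circles positively, and extend it to be constant
along $Y$. Since $\xi$ contains $Y$, it is the kernel of $dy-v\,d\theta$ for a function $v$
vanishing on $A$. The contact condition says that $Yv>0$. Thus $(v,y,\theta)$ are coordinates
near $A$, in which
$$
\mu=G(v,y,\theta)\,(dy-v\,d\theta),\qquad \p_vG>0,\qquad \p_vf>0 .
$$
For any form of this shape, positivity of its differential on the pages means exactly that
$\p_vG>0$.

Given $\theta_*\in I$, we can choose $y$ so that $G(0,y,\theta_*)$ is a constant $\ell$. These
coordinate systems can be taken to depend smoothly on $\theta_*$. Hence there are constants
$w,\kappa,c_0>0$, independent of $A$ and $\theta_*$, such that $\{|v|\le w\}$ lies in the chosen
neighborhood of $A$, and on it
\begin{equation}\label{eq:uniform}
G,\ \p_vG,\ \p_vf\ \ge2\kappa,\qquad |G(0,y,\theta)-\ell|\le c_0|\theta-\theta_*| .
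\end{equation}

\subsubsection*{Making the data invariant}
Let $N$ be a large even integer, and for $i\in\ZZ/N$ put $I_i^t=[(i-t)/N,(i+t)/N]$. For each $i$
choose a system $C_i\in\cC_{i\bmod2}$ whose arc contains $I_i^1$. For every annulus $A$ of $C_i$
we make two modifications over the interior of $I_i^1$, using the coordinates with
$\theta_*=i/N$. The modifications for different pairs $(i,A)$ have disjoint supports: indices of
different parity use different annuli, and indices of equal parity use disjoint time intervals.

First add to $G$ the function
$$
\chi(|v|/w)\,\chi_i(\theta)\,\bigl(\ell-G(0,y,\theta)\bigr),
$$
where $\chi_i$ is a cutoff function equal to $1$ on $I_i^{0.9}$. By \eqref{eq:uniform} this
function and its $v$--derivative are $O(1/N)$. So for large $N$ we still have $\p_vG>\kappa$, and
now $G=\ell$ on $A$ over $I_i^{0.9}$.

Next replace $G$ by $(1-\zeta)G+\zeta(\ell+\kappa v)$. Here $\zeta(v,\theta)$ is a cutoff function
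with $v\,\p_v\zeta\le0$, supported in $[-2\delta,2\delta]\times I_i^{0.9}$ and equal to $1$ on
$$
D=[-\delta,\delta]\times I_i^{0.8},
$$
for a small $\delta>0$. The $v$--derivative remains positive, since $\ell+\kappa v-G$ has the sign
opposite to that of $v$. In the same way, modify $f$ to a function $f'$ with $\p_vf'>0$ which
equals $f|_A+\kappa v$ over $D$. We do not change $g$. We call $S^1\times D$ the \emph{box} of
$(i,A)$. On it the contact form is now of type \eqref{eq:model}, with $\alpha=-v\,d\theta$ and
$H=\ell+\kappa v$.

\subsection{Cutting the pages}\label{sec:cutting}

For each box choose a closed \emph{cutting interval} that contains $I_i^{0.6}$ in its interior and
lies in the interior of $I_i^{0.7}$. Do this so that the endpoints of all these intervals are
distinct. Choose a diffeomorphism $\tau:I_i^{0.8}\to[-2,2]$ taking the cutting interval to
$[-\tau_0,\tau_0]$. Identify $D$ with $[-2,2]^2$ by $(2v/\delta,\tau(\theta))$, give it the
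Euclidean metric, and replace $H$ by
$$
H=\ell+\tfrac12\kappa\delta\,h .
$$
This is positive for small $\delta$, and is unchanged near $\p D$.

We also arrange \eqref{eq:ellipsoid}. The Morse lemma gives positively oriented coordinates near
each extremum in which $1/H$ has the required form. Choose an area form on $D$ that is standard in
these coordinates close to the extrema, equals $d\alpha$ near $\p D$, and has the same total area
as $d\alpha$. By Moser's theorem, a diffeomorphism supported in the interior of $D$ carries it to
$d\alpha$. Transport $H$ and the metric by this diffeomorphism.

Let $\mu'$ be the resulting contact form for $\xi$. For large $N$ and small $\delta$ it is
$\epsilon$--close to $\mu$. Let $\pP$ consist of $B$ and the four critical circles in each box.
Let $\gG$ be the foliation of $M\setminus\pP$ given by the gradient foliations inside the boxes and
by the pages outside. It is smooth, since the two agree near the boundary of each box.

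\begin{lemma}\label{lem:abcd}
The triple $(\mu',\pP,\gG)$ satisfies conditions {\rm(a)--(d)} of Proposition~\ref{prop:lift}, and
the ends of each leaf converge to distinct orbits.
\end{lemma}
\begin{proof}
Conditions (a) and (b) hold by construction. For (d), let $\eta$ be the restriction to $T\gG$ of
$df'$ outside the boxes and of $dH$ inside. Both equal $\kappa\,dv$ near the boundary of a box.
Inside, \eqref{eq:dH} gives $dH(Y)=H>0$. The remaining requirements follow from
Proposition~\ref{prop:book}, with $\lambda'=\lambda_*$.

We turn to (c). By Lemma~\ref{lem:plug}(iv), a leaf contained in a box is a cylinder joining two
distinct orbits, at most one of which is a saddle. By parts (i)--(iii) of that lemma, the other
leaves are obtained as follows. Take the page at time $\theta$, and cut it along the level circle
of each box whose cutting interval contains $\theta$. The leaves correspond to the resulting
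pieces. If $\theta$ is interior to the cutting interval, the two sides of the circle become ends at
the maximum and at the minimum of the box. If $\theta$ is an endpoint, both become ends at the same
saddle.

Every $\theta$ lies in some $I_i^{0.6}$. So the cuts of the first kind include all circles of the
system $C_i$, and by Lemma~\ref{lem:small} they leave only small pieces. There is at most one cut
of the second kind. By the same lemma it separates a small piece into two small pieces, so its two
sides belong to different leaves. This proves (c) and the last claim.
\end{proof}

\subsection{Correcting the conformal factor}

We now approximate $g$ by a function $\hat g$ for which $e^{-\hat g}\mu'$ is still positive on the
leaves.

Define $g_i$ over $I_i^1$ by replacing $\sigma$ in \eqref{eq:mu} with its supremum on each
component of $[\min f,\infty)\setminus C_i$. Then $|g_i-g|<\epsilon$, the function $g_i$ is locally
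constant away from the annuli of $C_i$, and $g_i=g$ near $B$. Take a partition of unity
$\varphi_i(\theta)$ with $\varphi_i$ supported in $I_i^{0.6}$. Outside the boxes, put
$$
\hat g=\sum_i\varphi_i(\theta)\,g_i .
$$
There it is smooth, locally constant on each page, and within $\epsilon$ of $g$. Near $B$ it equals
the constant $g$.

Consider a box with index $i$. On its two sides $\{v=\pm\delta\}$, the function $\hat g$ is given by
functions $\hat g_\pm(\theta)$, which agree outside $I_i^{0.6}$. Near each endpoint of the cutting
interval they equal one and the same constant, because one of $\varphi_{i\pm1}$ is identically $1$
there.

Extend $\hat g$ to $D$ minus the two extrema, constant along gradient lines, as follows. On lines
meeting $\p D$ use the boundary values, which is consistent by Lemma~\ref{lem:plug}(i). On each
saddle and its four separatrices use the constant belonging to the corresponding endpoint. On the
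interval of lines from the minimum to the maximum, interpolate smoothly between these two constants,
keeping $\hat g$ constant near the ends of the interval. A line passing close to a separatrix of a
saddle follows one of the two incoming separatrices of that saddle. So the extension is constant
near each saddle and its separatrices, and is therefore smooth.

Near the maximum, replace $\hat g$ by $(1-\zeta)\hat g+\zeta\min_D\hat g$, where $\zeta$ is a cutoff
function which is a monotone function of $H$ and equals $1$ close to the maximum. Near the minimum
do the same with $\max_D\hat g$. Now $\hat g$ is smooth on $D$, constant near each critical point,
and nonincreasing along gradient lines. Its values lie between its extreme values on $\p D$, so
$|\hat g-g|<2\epsilon$ on the box.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The form $\lambda_1=e^{-\hat g}\mu'$ is $3\epsilon$--close to $e^{-g}\mu$, hence $4\epsilon$--close
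to the original $\lambda_0$. Its differential is positive on the leaves of $\gG$. Outside the boxes
this holds because $\hat g$ is locally constant on leaves. Inside it follows from \eqref{eq:dH},
because $e^{-\hat g}H$ has positive derivative along the gradient lines of $H$. Near each orbit of
$\pP$ the form $\lambda_1$ is a constant multiple of $\mu'$, so these orbits remain standard.
Conditions (c) and (d) are not affected by the conformal change.

Finally apply Lemma~\ref{lem:generic} to the complement of a small closed neighborhood of $\pP$ that
contains no other closed orbits. This gives a nondegenerate form $\lambda$, arbitrarily
$C^\infty$--close to $\lambda_1$ and equal to it near $\pP$. It still satisfies (a)--(d), and
Proposition~\ref{prop:lift} and Lemma~\ref{lem:abcd} complete the proof.
\end{proof}

\section{Obstructions}\label{sec:obstr}

In this section a leaf means the projection to $M\setminus\pP$ of a nontrivial leaf of a stable
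foliation.

\subsection{Four punctures are needed}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Suppose all leaves have at most three punctures. Call a leaf \emph{large} if the image of its
fundamental group in $\pi_1(M)$ is not cyclic.

\emph{Case 1: no leaf is large.}
By Lemma~\ref{lem:stable}(ii) and invariance of domain, the union of the index $2$ leaves is an open
set, fibered by these leaves over a $1$--manifold. A circle component of the base sweeps out an open
and closed subset of $M\setminus\pP$, so there is at most one. Let $\mathcal R$ be the finite set of
rigid leaves, together with one leaf from the circle component if there is one.

Cover $M$ by three open sets: a tubular neighborhood of $\pP$, a union of disjoint tubular
neighborhoods in $M\setminus\pP$ of the leaves in $\mathcal R$, and the complement of $\pP$ and these
leaves. Each component of each set is homotopy equivalent to an orbit or a leaf that it contains, so
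it has cyclic image in $\pi_1(M)$. By Gromov's vanishing theorem \cite{Gro}, a closed $3$--manifold
with an amenable open cover of multiplicity at most three has zero simplicial volume. This is
impossible for hyperbolic $M$.

\emph{Case 2: some leaf is large.}
A large leaf has three punctures. Call a compact pair of pants in it a \emph{core} if its complement
consists of three annuli. Every compact pair of pants in a leaf with noncyclic image in $\pi_1(M)$ is
a core, and any two cores in a large leaf intersect.

Since the leaves are cooriented and closed in $M\setminus\pP$, they have no holonomy. So a core has a
product neighborhood whose slices lie in leaves. Those leaves are then large, and the slices are
cores of them. As cores in one leaf intersect, distinct slices lie in distinct leaves, and disjoint
product neighborhoods meet no common leaf. The large leaves therefore form a Hausdorff
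$1$--manifold.

This manifold is compact by Lemma~\ref{lem:stable}(iii). Indeed, if large leaves break into two rigid
leaves, these have five punctures in total. They are thus a cylinder and a thrice punctured sphere,
and the latter is large.

Choose a circle of large leaves. Since cores are unique up to isotopy, we can choose them smoothly
along the circle. We obtain an embedded bundle $Q\subset M$ of pairs of pants over $S^1$, which is
Seifert fibered. As $M$ is irreducible and atoroidal, each torus of $\p Q$ bounds a solid torus or
lies in a ball. The second option is excluded, because the boundary circles of a core are nontrivial
in $\pi_1(M)$. The solid torus cannot contain $Q$, whose image in $\pi_1(M)$ is not cyclic. Hence $M$
is a Dehn filling of $Q$, and so is not hyperbolic.
\end{proof}

\subsection{Overtwisted forms without foliations}\label{sec:ot}

Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ act on $T^2$, and let $e^{\pm c}$ be
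its eigenvalues. Near $0$, take linear symplectic coordinates along the eigenspaces and write them as
$\sqrt{2r}\,(\cos\phi,\sin\phi)$. The area form is then $dr\wedge d\phi$, and $A$ is the time-one map
of the Hamiltonian $\pm c\,r\sin2\phi$. Replace $0$ by the circle $\{r=0\}$, using $(r,\phi)$ as
smooth coordinates. We get a one-holed torus $S$ with an area form $\omega$ and an area preserving
diffeomorphism $\psi$. Its interior periodic points are those of $A$. On the boundary the only
periodic points are four fixed points, with eigenvalues $e^{\pm2c}$. Thus all periodic points are
hyperbolic with positive eigenvalues.

Since $\psi^*-1$ is invertible on $H^1(S;\RR)$, there is a primitive $\beta$ of $\omega$ with
$\psi^*\beta-\beta=d\tau$ for a positive function $\tau$. The contact form $dt+\beta$ descends to
$$
M_8=(S\times\RR)\big/\bigl((p,t)\sim(\psi(p),t-\tau(p))\bigr).
$$
Its Reeb flow is tangent to the boundary and has return map $\psi$, so all its closed orbits are
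nondegenerate and even. It is well known that $M_8$ is the exterior of the figure eight knot.

\begin{lemma}\label{lem:planar}
A compact oriented properly embedded surface $\Sigma\subset M_8$ whose components have genus zero has
intersection number zero with every closed curve in the interior.
\end{lemma}
\begin{proof}
Otherwise $\Sigma$ represents a nonzero multiple of the generator $[S]$ of
$H_2(M_8,\p M_8)\cong\ZZ$. Then $[\p\Sigma]$ is a nonzero multiple of $[\p S]$ in $H_1(\p M_8)$, so
each component of $\p\Sigma$ is contractible in $\p M_8$ or parallel to $\p S$. The mapping torus of
$A$ on $T^2$ is the union of $M_8$ with a solid torus whose meridian is $\p S$. Capping $\Sigma$ in
this solid torus gives a union of singular spheres having nonzero intersection number with a closed
curve. But a torus bundle over the circle has $\pi_2=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:no}]
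Embed $M_8$ in a ball in $M$, preserving orientation, and extend its contact form to a neighborhood.
As $M_8$ is homotopy equivalent to a $2$--complex with $H^2(M_8;\ZZ)=0$, all cooriented plane fields
on it are homotopic. So $\xi$ is homotopic to a plane field that agrees with our contact structure
near $M_8$. By the relative existence theorem for overtwisted structures \cite{Eli,BEM}, this plane
field is homotopic relative to $M_8$ to an overtwisted contact structure. The latter is isotopic to
$\xi$ by Eliashberg's classification \cite{Eli}. After moving the embedding, $\xi$ therefore has a
contact form $\lambda$ extending $dt+\beta$. By Lemma~\ref{lem:generic} with $U=M\setminus M_8$, we
may take $\lambda$ nondegenerate. The set $M_8$ is invariant under its Reeb flow.

It suffices to prove the second statement of the theorem, since it implies the first. Fix $E$, and a
closed orbit in the interior of $M_8$ with minimal period greater than $E$. Every $\lambda'$
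sufficiently $C^2$--close to $\lambda$ has two properties.
\begin{enumerate}
\item It has a closed orbit $\gamma$ in the interior of $M_8$ with minimal period greater than $E$.
This holds because hyperbolic orbits persist.
\item All its closed orbits of period at most $E$ that meet $M_8$ are even. Otherwise a limit would
give a closed orbit of $\lambda$ that meets $M_8$, hence lies in it, and whose linearized return map
has trace at most $2$.
\end{enumerate}
Suppose such a $\lambda'$ is nondegenerate and has a stable foliation with energies at most $E$. All
asymptotic orbits have period at most $E$, so $\gamma$ is disjoint from $\pP$ and positively
transverse to the leaves. There are only finitely many rigid leaves, so $\gamma$ meets a leaf of
index $2$. By Lemma~\ref{lem:stable}(i) the asymptotic orbits of that leaf are odd, and by (2) they
miss $M_8$. Enlarge $M_8$ by a thin collar so that it still misses them and its boundary is
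transverse to the leaf. The leaf then intersects it in a compact surface of genus zero having
positive intersection number with $\gamma$. This contradicts Lemma~\ref{lem:planar}.
\end{proof}

\end{document}
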